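\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\lra}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On the reduction of the local-global conjecture for zero-cycles to surfaces}
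\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a number field and let $\ell$ be a prime. We prove that the $\ell$-primary part of the local-global conjecture for zero-cycles, in its approximation form, holds for all smooth projective varieties over $K$ if it holds for surfaces. For odd $\ell$, it is enough to know its existence part for surfaces. For simply connected varieties over arbitrary number fields and every $\ell$, we show that the conjecture is equivalent to a Hasse principle for simply connected surfaces over $\QQ$ on which the $\ell$-primary Brauer--Manin condition is empty.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a number field $K$. By class field theory, a zero-cycle on $X$, viewed over all completions $K_v$, is orthogonal to $\Br(X)$. Colliot-Th\'el\`ene and Sansuc \cite{CTSan} and Kato and Saito \cite{KS2} conjectured that there is no other relation among the local classes of global zero-cycles (cf.\ \cite{CT}, \cite[\S 1.1]{Wit}). For curves this follows from the finiteness of the Tate--Shafarevich group of the Jacobian (Saito \cite{Sai}). Harpaz and Wittenberg \cite{HW} proved a fibration theorem for it when the generic fiber is rationally connected. For other varieties little is known, already in dimension two; see \cite{CTSS} for recent conditional results on surfaces dominated by products of hyperelliptic curves. This paper shows that dimension two is the general case.

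\subsection*{The local-global conjecture}
Fix a prime $\ell$, and write $M^\wedge=\varprojlim_r M/\ell^r$ for an abelian group $M$. Put $C(X_v)=\CH_0(X_{K_v})$ if $v$ is finite. If $v$ is infinite, let $C(X_v)$ be the quotient of $\CH_0(X_{K_v})$ by the norms from $X_{\mathbb{C}}$. Set
$$
\bC(X)=\prod_v C(X_v)^\wedge .
$$
The sum of the local invariants gives a pairing $\bC(X)\times\Br(X)(\ell)\to\QQ/\ZZ$. We denote its left kernel by $\bC(X)^{\Br}$. The conjecture splits into its primary parts, and we use it in the following form.

\begin{conj}\label{conj}
Let $X$ be as above.
\begin{itemize}
\item[$(E_\ell)$] For every $z\in\bC(X)^{\Br}$ and every $r\geq1$, there is $c\in\CH_0(X)$ with $c\equiv z_v$ in $C(X_v)/\ell^r$ for all $v$.
\item[$(E^1_\ell)$] If some $z\in\bC(X)^{\Br}$ has degree $1$ at the finite places, then $X$ has a zero-cycle of degree prime to $\ell$.
\end{itemize}
\end{conj}

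The approximation statement $(E_\ell)$ implies the existence statement $(E^1_\ell)$. Both follow from the exactness of the complex $(E)$ of \cite[\S 1.1]{Wit}.

\subsection*{Two reduction problems}
The first problem is whether Conjecture \ref{conj} reduces to surfaces. The weak Lefschetz theorem preserves the Brauer group down to dimension three (cf.\ Colliot-Th\'el\`ene's appendix to \cite{PV}). A surface in a threefold has new geometric Brauer classes, and these may impose new conditions.

The second problem is whether existence implies approximation. Liang \cite{Lia} deduced results on zero-cycles on rationally connected varieties from hypotheses on rational points over all finite extensions of $K$. His method was carried to K3 surfaces by Ieronymou \cite{Ier} and to other obstructions in \cite{BGN}. In this method an approximation hypothesis is needed to reach an approximation conclusion.

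\subsection{Main results}
We call a variety \emph{nice} if it is smooth, projective and geometrically connected.

\begin{thm}\label{mainthm}
Let $K$ be a number field and let $\ell$ be a prime.
\begin{itemize}
\item[(a)] If $(E_\ell)$ holds for all nice surfaces over $K$, then it holds for all nice varieties over $K$. The same is true of $(E^1_\ell)$.
\item[(b)] Assume that $\ell$ is odd. If $(E^1_\ell)$ holds for all nice surfaces over $K$, then $(E_\ell)$ holds for all nice varieties over $K$.
\end{itemize}
\end{thm}

For simply connected varieties we can also treat $\ell=2$, descend to $\QQ$, and remove the Brauer--Manin condition. The next theorem is unconditional.

\begin{thm}\label{scthm}
Let $X$ be a nice simply connected variety over a number field $K$. Let $\ell$ be a prime, $z\in\bC(X)^{\Br}$ and $r\geq1$. There is a nice simply connected surface $S$ over $\QQ$ with the following properties.
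\begin{itemize}
\item[(i)] $S$ has points over all completions of $\QQ$, and $\Br(S)/\Br(\QQ)$ is $\ell$-divisible.
\item[(ii)] If $S$ has a closed point of degree prime to $\ell$, then there is $c\in\CH_0(X)$ with $c\equiv z_v$ in $C(X_v)/\ell^r$ for all $v$.
\end{itemize}
\end{thm}

\begin{cor}\label{sccor}
For every prime $\ell$, the following statements are equivalent.
\begin{itemize}
\item[(1)] $(E_\ell)$ holds for all nice simply connected varieties over all number fields.
\item[(2)] Let $S$ be a nice simply connected surface over $\QQ$ such that $\Br(S)/\Br(\QQ)$ is $\ell$-divisible. If $S$ has points over all completions of $\QQ$, then it has a closed point of degree prime to $\ell$.
\end{itemize}
\end{cor}

\begin{rem}
These results are reductions. We do not prove Conjecture \ref{conj} for any new variety. The first problem above is solved completely. The second remains open when $\ell=2$ and $X$ is not simply connected.
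\end{rem}

\subsubsection*{Local results}
The passage from existence to approximation rests on the following statement over a local field. It says that a congruence between zero-cycles can be forced, over all finite extensions at once, by equations which are free to vary in an open set. For a variety $Y$ with a very ample line bundle $\CO(1)$, put
$$
V_{a,b}=H^0(Y,\CO(a))\otimes H^0(\PP^1,\CO(b)).
$$

\begin{prop}\label{local}
Let $k$ be a local field of characteristic $0$, let $Y$ be a nice variety over $k$ of positive dimension, let $y\in Y(k)$ and let $n\geq1$. There is an integer $b_0\geq1$ with the following property. For every positive multiple $b$ of $b_0$, all sufficiently large $s$ and all sufficiently divisible $a$, there are nonempty open subsets $\CU_1,\dots,\CU_s$ of $V_{a,b}$ such that, for any $F_i\in\CU_i$:
\begin{itemize}
\item[(i)] each $F_i(y,\cdot)$ has a zero in $\PP^1(k)$;
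\item[(ii)] if $L/k$ is finite, $x\in Y(L)$, and each $F_i(x,\cdot)$ has a zero in $\PP^1(L)$, then $x-y\in n\CH_0(Y_L)$.
\end{itemize}
\end{prop}

\subsection{Sketch of proofs}
\subsubsection{Passing to a surface}
Let $S$ be a smooth ample divisor in a threefold $X$. The new Brauer classes on $S$ are controlled by the Galois invariant characters of the vanishing lattice. For a sufficiently ample linear system, the monodromy coinvariants of this lattice are zero integrally. Hilbert's irreducibility theorem then gives surfaces with no new $\ell$-primary classes. We choose $S$ in a suitable pencil so that it also carries the given local cycles at every place. The use of a pencil, and of Hilbert's theorem to specialize Brauer groups, comes from the fibration method \cite{Sko1,Har}.

\subsubsection{Passing from existence to approximation}
Suppose that the adelic cycle is an adelic point $(y_v)$ of a variety $Y$ of dimension at least $3$. We approximate the equations of Proposition \ref{local} over $K$. They define a finite cover $W\to Y$ with no new $\ell$-primary Brauer classes. At finitely many prescribed places, \emph{every} zero-cycle of degree $m$ on $W$ maps to $my_v$ modulo $\ell^r$. Hence a zero-cycle of degree prime to $\ell$ on $W$ solves the approximation problem.

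It remains to turn adelic cycles into adelic points. In general we use the Hilbert scheme of points of a surface, and this is where $\ell$ has to be odd. In the simply connected case we use a finite extension of $K$, following Liang \cite{Lia}.

\subsection{Notation and terminology}
\subsubsection*{Groups and cohomology}
We write $M(\ell)$ for the $\ell$-primary torsion of $M$, and $\Lambda=\QQ_\ell/\ZZ_\ell(1)$. Cohomology is \'etale. By the Kummer sequence, $\Br(X)(\ell)$ is the quotient of $H^2(X,\Lambda)$ by $\Pic(X)\otimes\QQ_\ell/\ZZ_\ell$. For a variety $X$ over $K$, let $\fB(X)$ be the cokernel of $\Br(K)(\ell)\to\Br(X)(\ell)$.

\subsubsection*{Varieties}
We write $\bar X=X_{\bar K}$ and $X_v=X_{K_v}$, and $G_K$ for the absolute Galois group. \emph{Simply connected} means $\pi_1(\bar X)=1$. We put $H_1(\bar X)=\pi_1^{\ab}(\bar X)^\wedge$. We freely use the Bertini theorems of \cite{AK}: in a nice variety over a field of characteristic $0$, a finite set of closed points lies on a smooth complete intersection curve and on smooth hypersurface sections of every large degree. In dimension at least $3$, so does a smooth curve in the latter statement.

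\subsubsection*{Places}
A finite place $v\nmid\ell$ is \emph{good} for a nice variety $X$ if $X_v$ has a smooth projective model. Its special fiber is denoted by $X_{k(v)}$. A morphism $Y\to X$ of nice varieties is \emph{full at $v$} if $Y(K_v)\neq\emptyset$ and $\CH_0(Y_v)\to\CH_0(X_v)/\ell$ is surjective. In that case $\CH_0(Y_v)^\wedge\to\CH_0(X_v)^\wedge$ is surjective.

\section{Preliminaries}
This section collects known facts.

\subsection*{Degrees}
Let $z\in\bC(X)^{\Br}$. Pairing $z$ with $\Br(K)(\ell)$ shows that $\deg z_v\in\ZZ_\ell$ is the same for all finite $v$. We call it $\deg z$. If $\ell=2$ and $v$ is real, then $\deg z_v\equiv\deg z \pmod 2$.

\subsection*{Good places}
\begin{lem}\label{good}
Let $X$ be a nice variety over $K$ and let $n$ be a power of $\ell$.
\begin{itemize}
\item[(a)] If $v$ is good, then specialization and the reciprocity map give an isomorphism of finite groups
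$$
\CH_0(X_v)/n\cong\pi_1^{\ab}(X_{k(v)})/n .
$$
Its degree zero part is the group of Frobenius coinvariants of $H_1(\bar X)/n$.
\item[(b)] Let $C\to X$ be a morphism from a nice curve such that $H^1(\bar X,\ZZ/\ell)\to H^1(\bar C,\ZZ/\ell)$ is injective. Then it is full at almost all places.
\end{itemize}
\end{lem}
\begin{proof}
Saito and Sato \cite[Cor. 0.10]{SS} proved that specialization $\CH_0(X_v)/n\to\CH_0(X_{k(v)})/n$ is bijective. Kato and Saito \cite{KS1} proved that the reciprocity map of $X_{k(v)}$ is an isomorphism of finite groups in degree zero. This gives (a).

For almost all $v$, the morphism in (b) extends to smooth projective models and $C(K_v)\neq\emptyset$. By smooth proper base change, $\pi_1^{\ab}(C_{k(v)})/\ell\to\pi_1^{\ab}(X_{k(v)})/\ell$ is then surjective. Now apply (a) to $C$ and $X$.
\end{proof}

\subsection*{Brauer groups}
\begin{lem}\label{weak}
Let $S$ be a smooth ample divisor in a nice variety $X$ of dimension at least $3$. Then $\pi_1(\bar S)\cong\pi_1(\bar X)$. Put $Q=H^2(\bar S,\Lambda)/H^2(\bar X,\Lambda)$. If $Q^{G_K}=0$, then $\Br(X)(\ell)\to\Br(S)(\ell)$ is surjective. If $\dim X\geq4$, then $Q=0$.
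\end{lem}
\begin{proof}
The first and last claims are the Lefschetz theorems. They also show that the cone of $R\Gamma(\bar X,\Lambda)\to R\Gamma(\bar S,\Lambda)$ lies in degrees $\geq2$. So the cokernel of $H^2(X,\Lambda)\to H^2(S,\Lambda)$ injects into the invariants of $H^2$ of the cone. Its image lies in $Q^{G_K}$.
\end{proof}

\begin{lem}\label{scBr}
Let $X$ be a nice simply connected variety over $K$.
\begin{itemize}
\item[(a)] $\fB(X)$ is the direct sum of a divisible group and a finite group.
\item[(b)] There is a finite Galois extension $K_1/K$ such that $\fB(X)\to\fB(X_F)$ is surjective for every finite extension $F/K$ linearly disjoint from $K_1$.
\item[(c)] The Weil restriction $R$ of $X$ to $\QQ$ is nice and simply connected, and $\fB(R)$ is a quotient of $\fB(X)$.
\item[(d)] If $Y\to X$ is a Severi--Brauer scheme, then $Y$ is simply connected and $\Br(X)\to\Br(Y)$ is surjective.
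\end{itemize}
\end{lem}
\begin{proof}
We have $H^1(\bar X,\Lambda)=0$ and $H^3(K,\Lambda)=0$. The Hochschild--Serre spectral sequence gives
\begin{equation}\label{formula}
\fB(X)=\mathrm{Coker}\big(\Pic(X)\otimes\QQ_\ell/\ZZ_\ell\lra H^2(\bar X,\Lambda)^{G_K}\big).
\end{equation}
This group is of cofinite type, which proves (a).

The image of $G_K$ in $\mathrm{Aut}\,H^2(\bar X,\Lambda)$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open \cite[\S 10.6]{Ser}. Let $K_1$ be the fixed field of that subgroup. If $F$ is linearly disjoint from $K_1$, then $G_F$ and $G_K$ have the same image. This proves (b).

The variety $\bar R$ is the product of the conjugates of $\bar X$. By the K\"unneth formula, $H^2(\bar R,\Lambda)$ is induced from $H^2(\bar X,\Lambda)$, so the two modules have the same invariants. The class of a line bundle on $X$ corresponds to the class of its norm on $R$. Hence (c) follows from \eqref{formula}.

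In (d), the geometric fibers of $f:Y\to X$ are projective spaces. Thus $\pi_1(\bar Y)=\pi_1(\bar X)$, $R^1f_*\GG_m=\ZZ$ and $R^2f_*\GG_m=0$. Since $H^1(X,\ZZ)=0$, the Leray spectral sequence gives the claim.
\end{proof}

\section{Local results}
\subsection{Division covers}
Let $k$, $Y$, $y$ and $n$ be as in Proposition \ref{local}. We say that a $k$-morphism $f:U\to Y$ is \emph{$n$-constant at $y$} if $f(u)-y\in n\CH_0(Y_L)$ for all finite $L/k$ and all $u\in U(L)$. Taking norms, we see that any zero-cycle of degree $m$ on $U$ then maps to $my$ in $\CH_0(Y)/n$.

\begin{lem}\label{division}
For every closed point $x\in Y$, there are a Zariski open $V\subset Y$ containing $x$ and $y$, and a finite \'etale cover $U\to V$ which is $n$-constant at $y$ and has a $k$-point above $y$.
\end{lem}
\begin{proof}
Let $d=\dim Y$. Choose forms $f_1,\dots,f_{d-1}$ of the same degree which cut out a nice curve $C\subset Y$ through $x$ and $y$. Let $J$ be its Jacobian. The subgroup $nJ(k)$ is open in $J(k)$. So there is $q\in C(k)$, different from $x$ and $y$, with $y-q\in nJ(k)$.

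Choose a form $g$ of the same degree as the $f_i$, vanishing at $q$ but not at $x$ or $y$. For a point $t$ of $Y$ with $g(t)\neq0$, let $C_t\subset Y$ be defined by
$$
f_i-\frac{f_i(t)}{g(t)}\,g=0\qquad(1\leq i\leq d-1).
$$
It contains $t$ and $q$, and it equals $C$ for $t=x$ and for $t=y$. Hence the $C_t$ form a family of nice curves with two sections over some open $V\ni x,y$.

Let $\mathcal{J}\to V$ be the relative Jacobian. Let $U$ be the inverse image of the section $t-q$ under multiplication by $n$. It is finite \'etale over $V$, and it has a $k$-point above $y$ by the choice of $q$. If $u\in U(L)$ lies above $t$, then $t-q$ is divisible by $n$ in $\mathcal{J}_t(L)$. This group is $\Pic^0(C_t)$, because $C_t(L)\neq\emptyset$. So $t-q$ and $q-y$ both lie in $n\CH_0(Y_L)$.
\end{proof}

An \'etale morphism is open on $k$-points. Applying the lemma over $L$, we recover the following known fact (cf.\ \cite[Lemme 1.8]{Wit}).

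\begin{cor}\label{constant}
For every finite extension $L/k$, the map $Y(L)\to\CH_0(Y_L)/n$ is locally constant.
\end{cor}

\subsection{Proof of Proposition \ref{local}}
Finitely many of the open sets in Lemma \ref{division} cover $Y$. Let $b_0$ be the product of the degrees of the corresponding covers, and let $b$ be a positive multiple of $b_0$.

Let $x\in Y$ be a closed point. A disjoint union of copies of one of these covers gives a cover $U\to V$ of degree $b$, with $x,y\in V$ and with the properties of Lemma \ref{division}. The residue fields at $x$ and $y$ are infinite, so $U\to V$ has a primitive element near these two points. After shrinking $V$, we may assume that $V=\{h\neq0\}$ for a form $h$, and that $U\subset V\times\mathbb{A}^1$ is defined by a monic polynomial $P\in\CO(V)[T]$ of degree $b$ with invertible discriminant.

Choose such data $(V_i,h_i,U_i,P_i)$, for $1\leq i\leq s$, with $Y=\bigcup V_i$. By repeating some of them we can take any large $s$. If $a$ is sufficiently divisible, then $a=e_i\deg h_i$ with $e_i$ large, and the homogenization $F_i^0$ of $h_i^{e_i}P_i$ lies in $V_{a,b}$. We show that small neighborhoods $\CU_i$ of the $F_i^0$ have the required properties.

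The polynomial $P_i(y,T)$ has a simple root in $k$. This persists under small perturbations, which gives (i).

For $x\in Y(\bar k)$ with homogeneous coordinates $x_j$, put
$$
\|h_i(x)\|=|h_i(x)|/\max_j|x_j|^{\deg h_i}.
$$
The $h_i$ have no common zero on $Y$. So they generate a power of each coordinate in the homogeneous coordinate ring. It follows that there is $\varepsilon>0$ such that the sets
$$
\Omega_i=\{x\in Y(\bar k):\|h_i(x)\|\geq\varepsilon\}
$$
cover $Y(\bar k)$. Every regular function on $V_i$ is bounded on $\Omega_i$. We apply this to the coefficients of $P_i$ and to the inverse of its discriminant. For $x\in\Omega_i$, the roots of $P_i(x,T)$ are then uniformly bounded, and their mutual distances are at least some $\eta>0$.

As $F_i\to F_i^0$, the coefficients of $F_i/h_i^{e_i}$ tend to those of $P_i$ uniformly on $\Omega_i$. So we can choose $\CU_i$ such that, for $F_i\in\CU_i$ and $x\in\Omega_i$, every zero of $F_i(x,\cdot)$ is finite and lies within $\eta/3$ of a root of $P_i(x,T)$.

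Now let $x\in Y(L)$ be as in (ii). Choose $i$ with $x\in\Omega_i$, and a zero $t\in L$ of $F_i(x,\cdot)$. Exactly one root of $P_i(x,T)$ lies within $\eta/3$ of $t$. It is fixed by $G_L$, so it belongs to $L$. Hence $x$ lifts to $U_i(L)$, and $x-y\in n\CH_0(Y_L)$. \qed

\subsection{Lifting a local class}
\begin{lem}\label{lift}
Let $X$ be a nice variety over $K$, let $z\in C(X_v)^\wedge$ and let $n=\ell^r$ with $r\geq1$. There is a finite set $T$ of closed points of $X_v$ with the following property. Let $f:Y\to X_v$ be a morphism of nice varieties over $K_v$ such that the image of $\CH_0(Y)$ in $\CH_0(X_v)/n$ contains the classes of the points of $T$. Then there is $z'\in C(Y)^\wedge$ such that $f_*z'-z$ is divisible by $n$ and orthogonal to $\Br(X_v)(\ell)$.
\end{lem}
\begin{proof}
Let $B$ be the image of $C(X_v)^\wedge$ in $\Hom(\Br(X_v)(\ell),\QQ/\ZZ)$. It is a finitely generated $\ZZ_\ell$-module, because $\Br(X_v)[\ell]$ is finite. Choose $T$ so that it generates $B/\ell$ and supports a cycle congruent to $z$ modulo $n$.

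For $f$ as in the statement, Nakayama's lemma shows that $C(Y)^\wedge\to B$ is surjective. Write $z=f_*z_1+nu$ with $z_1\in\CH_0(Y)$ and $u\in C(X_v)^\wedge$. Choose $u'\in C(Y)^\wedge$ with the same image in $B$ as $u$, and put $z'=z_1+nu'$.
\end{proof}

If $v$ is finite, pairing with $\Br(K_v)(\ell)$ shows that $\deg z'=\deg z$.

\section{Proof of Theorem \ref{mainthm}}
\subsection{Hypersurface sections}
\begin{lem}\label{monodromy}
Let $X$ be a nice complex threefold with a very ample $\CO(1)$, and let $m\geq4$. Let $S$ be a smooth member of a Lefschetz pencil in $|\CO(m)|$. Put $V=\mathrm{Ker}(H_2(S,\ZZ)\to H_2(X,\ZZ))$. Then the coinvariants of $V$ under the monodromy of the pencil are zero.
\end{lem}
\begin{proof}
The group $V$ is generated by vanishing cycles, and these are conjugate up to sign. The monodromy group of the pencil is that of the full linear system \cite{Lam}.

As in \cite{Bea}, we use a member with a worse singularity than a node. Fix a point $x\in X$, and consider the sections of $\CO(m)$ whose $3$-jet at $x$ is $u_1^2+u_2^2+u_3^3$ in local coordinates. The sections vanishing to order $4$ at $x$ have no other base point. So a general section with this jet has a singularity of type $A_2$ at $x$ and is smooth elsewhere. The linear system induces a versal deformation of this singularity, since it contains all $1$-jets.

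Hence there are vanishing cycles $\delta,\delta'$ with $\delta\cdot\delta'=\pm1$. The Picard--Lefschetz transformation attached to $\delta$ sends $\delta'$ to $\delta'\pm\delta$. Thus $\delta$ is zero in the coinvariants, and so is every vanishing cycle.
\end{proof}

\begin{prop}\label{section}
Let $X$ be a nice variety over $K$ of dimension at least $3$. Let $\Sigma$ be a sufficiently large finite set of places. For each $v\in\Sigma$, let finitely many nonempty open subsets $\CU_{v,j}\subset X(L_{v,j})$ be given, with $L_{v,j}/K_v$ finite. Then there is a smooth ample divisor $S\subset X$ such that:
\begin{itemize}
\item[(a)] $\Br(X)(\ell)\to\Br(S)(\ell)$ is surjective;
\item[(b)] $S(L_{v,j})$ meets $\CU_{v,j}$ for all $v\in\Sigma$ and all $j$;
\item[(c)] $S\to X$ is full at every $v\notin\Sigma$.
\end{itemize}
\end{prop}
\begin{proof}
Fix a very ample $\CO(1)$ and a smooth curve $C_0\subset X$ cut out by general hyperplanes. By Lemma \ref{good}, we may assume that every $v\notin\Sigma$ is good for $X$ and that $C_0\to X$ is full at such $v$.

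Choose $m\geq4$ large, and let $P=|\CO(m)|$. There is a smooth member $S_0\in P(K)$ containing $C_0$. For each $v\in\Sigma$ there is a smooth member in $P(K_v)$ which satisfies (b) at $v$. Condition (b) at $v$ is open on the smooth members, by the implicit function theorem. For $v\notin\Sigma$, the group $\CH_0(X_v)/\ell$ is finite, so fullness at $v$ is witnessed by finitely many closed points. By Corollary \ref{constant} it is an open condition as well.

By weak approximation, choose a smooth member $S_1\in P(K)$ which satisfies (b) and is general enough that $S_0$ and $S_1$ span a Lefschetz pencil. Its base locus contains a nice curve to which Lemma \ref{good}(b) applies. So there is a finite set $\Sigma'\supset\Sigma$ such that every smooth member of the pencil is full at every $v\notin\Sigma'$. A smooth member $S$ of the pencil therefore satisfies (b) and (c) if it is close to $S_1$ at $\Sigma$ and close to $S_0$ at $\Sigma'\setminus\Sigma$.

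If $\d im X\geq4$, condition (a) holds by Lemma \ref{weak}. Suppose that $\dim X=3$. With $Q$ as in Lemma \ref{weak}, the groups $Q[\ell]$ form a finite locally constant sheaf on the open subset of $\PP^1_K$ parametrizing smooth members. Over $\mathbb{C}$ its stalk is $\Hom(V,\mu_\ell)$, because $H^2(-,\Lambda)=\Hom(H_2(-,\ZZ),\Lambda)$. By Lemma \ref{monodromy}, the monodromy has no nonzero invariants on it.

For $S$ in a Hilbert subset of $\PP^1(K)$, the image of $G_K$ is the whole monodromy group of this sheaf. Then $Q[\ell]^{G_K}=0$, so $Q^{G_K}=0$, and (a) holds by Lemma \ref{weak}. A Hilbert subset is dense in $\prod_{v\in\Sigma'}\PP^1(K_v)$ \cite{Eke}. So all three conditions can be met.
\end{proof}

\begin{cor}\label{surface}
Let $\dim X\geq2$, $z\in\bC(X)^{\Br}$ and $r\geq1$. There are a nice surface $i:S\hookrightarrow X$ and $z'\in\bC(S)^{\Br}$ with $\deg z'=\deg z$ and $i_*z'\equiv z \pmod{\ell^r}$.
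\end{cor}
\begin{proof}
By induction, it is enough to lower the dimension by one when $\dim X\geq3$. Take $\Sigma$ as in Proposition \ref{section}. For $v\in\Sigma$, let $T_v$ be the set given by Lemma \ref{lift} for $z_v$. For $x\in T_v$, take a neighborhood of $x$ in $X(K_v(x))$ on which the class modulo $\ell^r$ is constant (Corollary \ref{constant}).

Let $S$ be given by Proposition \ref{section} for these open sets. Define $z'_v$ by Lemma \ref{lift} if $v\in\Sigma$. If $v\notin\Sigma$, let $z'_v$ be any preimage of $z_v$. Then $i_*z'-z$ is divisible by $\ell^r$, has degree zero, and is orthogonal to $\Br(X)(\ell)$. By (a), $z'$ is orthogonal to $\Br(S)(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(a)]
Taking the product with a projective space changes neither $\CH_0$ nor $\Br$. So we may assume that $\dim X\geq2$. Apply the hypothesis to $S$ and $z'$ from Corollary \ref{surface}, and push the resulting cycle forward to $X$.
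\end{proof}

\subsection{Covers which force an approximation}
\begin{prop}\label{force}
Let $Y$ be a nice variety over $K$ of dimension at least $3$. Let $(y_v)\in\prod_vY(K_v)$, and let $n$ be a power of $\ell$. For every sufficiently large finite set of places $\Sigma$, there is a finite morphism of nice varieties $W\to Y$, with $\dim W=\dim Y$, such that:
\begin{itemize}
\item[(a)] $\pi_1(\bar W)\cong\pi_1(\bar Y)$, and $\Br(Y)(\ell)\to\Br(W)(\ell)$ is surjective;
\item[(b)] for $v\in\Sigma$, the morphism $W_v\to Y_v$ is $n$-constant at $y_v$, and $y_v$ lifts to $W(K_v)$;
\item[(c)] $W\to Y$ is full at every $v\notin\Sigma$.
\end{itemize}
\end{prop}
\begin{proof}
Assume that all $v\notin\Sigma$ are good for $Y$, and fix a very ample $\CO(1)$ over $K$. We apply Proposition \ref{local} at all $v\in\Sigma$ with the same integers $b\geq\dim Y$, $s$ and $a$. We obtain open sets $\CU_{v,i}\subset V_{a,b}\otimes K_v$.

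Put $Y_0=Y$. We shall choose $F_i\in V_{a,b}$ lying in $\CU_{v,i}$ for all $v\in\Sigma$, and let $Y_i\subset Y_{i-1}\times\PP^1$ be the zero scheme of the pullback of $F_i$. We require $Y_i$ to be nice and finite over $Y$, and to satisfy (a) and (c). Then $W=Y_s$ satisfies (b) by Proposition \ref{local}.

Suppose that $Y_{i-1}$ has been constructed. It is finite over $Y$, so $V_{a,b}$ gives an ample linear system without base points on $Y_{i-1}\times\PP^1$. A general member is smooth by Bertini's theorem. It is finite over $Y_{i-1}$, because $b+1$ general sections of $\CO(a)$ have no common zero on $Y$. Since $\dim(Y_{i-1}\times\PP^1)\geq4$, every smooth member satisfies (a) by Lemma \ref{weak}. It remains to arrange (c).

Choose a general $F\in V_{a,b}$ lying in all the $\CU_{v,i}$. Let $T_0,T_1$ be the coordinates on $\PP^1$. Choose $g\neq0$ in $H^0(Y,\CO(a))$, and put
$$
F_i=F+\lambda\, g\,T_0T_1^{b-1},\qquad\lambda\in K.
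$$
For all but finitely many $\lambda$, the scheme $Y_i$ is smooth and finite over $Y$. For every $\lambda$, it contains $\{F=T_0=0\}$, which is a smooth ample divisor in $Y_{i-1}$. We apply Lemma \ref{good}(b) to a general curve section of this divisor. This gives a finite set $\Sigma'\supset\Sigma$, independent of $\lambda$, outside which $Y_i\to Y$ is full.

Let $v\in\Sigma'\setminus\Sigma$. The fullness of $Y_{i-1}\to Y$ at $v$ is witnessed by finitely many closed points. By Corollary \ref{constant}, we can move them off $\{g=0\}$. Above each of them, $gT_0T_1^{b-1}$ has a simple rational zero. So if $|\lambda|_v$ is large, they lift to $Y_i$ with the same residue fields, and $Y_i\to Y$ is full at $v$.

For $v\in\Sigma$, we have $F_i\in\CU_{v,i}$ if $|\lambda|_v$ is small. Weak approximation gives a $\lambda$ satisfying all these conditions.
\end{proof}

\subsection{From adelic cycles to adelic points}
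In this subsection $\ell$ is odd and $X$ is a nice surface over $K$. The Hilbert scheme $M=X^{[N]}$ is a nice variety of dimension $2N$. For $N\geq2$, its locus $E$ of nonreduced subschemes is a geometrically irreducible divisor \cite{Fog}. We write $[\xi]$ for the zero-cycle of a point $\xi$ of $M$.

\begin{lem}\label{points}
Let $z\in\bC(X)^{\Br}$ and $n=\ell^r$ with $r\geq1$. There are $N\geq2$ and $(\xi_v)\in\prod_vX^{[N]}(K_v)$ such that $([\xi_v])$ lies in $\bC(X)^{\Br}$ and is congruent to $z$ modulo $n$.
\end{lem}
\begin{proof}
Fix a closed point $h\in X$ of degree $e=\ell^ae'$, with $\ell\nmid e'$. Choose an integer $N_0$ divisible by $2e'$ with $N_0\equiv\deg z\pmod{n\ell^a}$. After adding an element of $n\ZZ_\ell\cdot h$ to $z$, we may assume that $\deg z=N_0$.

For each finite $v$, we choose a nice curve $C_v\subset X_v$ containing $h$, and a class $z'_v\in\Pic(C_v)^\wedge$ as in Lemma \ref{lift}. By Lemma \ref{good}(b), we can take $C_v$ to be the base change of one curve over $K$ for almost all $v$. So the genus of $C_v$ is bounded.

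Write $\Pic(C_v)=\Pic^0(C_v)\oplus\ZZ D_v$, where $\deg D_v$ divides $e$. The group $\Pic^0(C_v)$ is open of finite index in the $K_v$-points of the Jacobian. Hence it surjects onto its $\ell$-adic completion. The coefficient of $D_v$ in $z'_v$ is $N_0/\deg D_v$, which lies in $\ZZ_\ell\cap\ZZ[1/\ell]=\ZZ$. Thus $z'_v$ is the class of a divisor of degree $N_0$.

Add the same large even multiple of $nh$ to all these divisors. By the Riemann--Roch theorem they become linearly equivalent to effective divisors $\xi_v$ of a common even degree $N$. These are $K_v$-points of $X^{[N]}$. At an infinite place $C(X_v)^\wedge=0$, and we take any $\xi_v$. One exists since $N$ is even.
\end{proof}

Brauer groups and Brauer--Manin sets of symmetric powers are studied in \cite{LLZ,CZ}. We need the following statement of that kind, and give a direct proof.

\begin{lem}\label{hilb}
Let $N\geq2$ and $(\xi_v)\in\prod_vM(K_v)$. If $([\xi_v])$ is orthogonal to $\Br(X)(\ell)$, then $(\xi_v)$ is orthogonal to $\Br(M)(\ell)$. Moreover, for every power $n$ of $\ell$ there is a class
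$$
\tau\in H^1(M,H_1(\bar M)/n)
$$
which is the universal class over $\bar K$ and satisfies $\tau(\xi_v)=0$ for all $v$.
\end{lem}
\begin{proof}
Pull back to the universal subscheme, and take the trace along its finite flat projection to $M$. This defines a Galois equivariant map
$$
\theta:R\Gamma(\bar X,\Lambda)\lra R\Gamma(\bar M,\Lambda).
$$
For $\alpha\in H^2(X,\Lambda)$, the value of $\theta\alpha$ at $\xi_v$ is the value of $\alpha$ on $[\xi_v]$.

\emph{Step 1: geometric cohomology.} Let $X^N_\circ$ be the complement of the diagonals in $X^N$. It is an \'etale $\mathfrak{S}_N$-cover of $M\setminus E$. The diagonals have codimension $2$, so $X^N_\circ$ and $X^N$ have the same cohomology in degrees $\leq2$.

The first two integral homology groups of a symmetric group are $2$-groups. Hence $H^i(\mathfrak{S}_N,\Lambda)=0$ for $i=1,2$. By Shapiro's lemma, $H^1(\mathfrak{S}_N,H^1(\bar X^N,\Lambda))=0$. So for $i\leq2$, the group $H^i(\bar M\setminus\bar E,\Lambda)$ injects into $H^i(\bar X^N,\Lambda)^{\mathfrak{S}_N}$.

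The pullback of $\theta\alpha$ to $X^N$ is $\sum_j\mathrm{pr}_j^*\alpha$. It follows that $\theta$ is bijective on $H^1$, so $H_1(\bar M)=H_1(\bar X)$. In degree $2$, the K\"unneth formula gives an exact sequence
$$
(\QQ_\ell/\ZZ_\ell)\cdot[E]\lra H^2(\bar M,\Lambda)\lra H^2(\bar X,\Lambda)\oplus\Alt .
$$
Here $\Alt$ is the group of continuous alternating forms on $H_1(\bar X)$ with values in $\Lambda$, and $\theta\alpha$ maps to $(\alpha,0)$. For $\beta\in H^2(M,\Lambda)$, let $b(\beta)\in\Alt^{G_K}$ be its second component.

\emph{Step 2: classes with $b(\beta)=0$.} We subtract from $\beta$ a multiple of $[E]$, which does not change its image in $\Br(M)$. We may then assume that its geometric class lies in $\theta H^2(\bar X,\Lambda)$.

On $H^0$, the map $\theta$ is multiplication by $N$. So the cone of $\theta$ has cohomology $\Lambda[N]$ in degree $-1$, and none in degrees $0$ and $1$. Since $\ell$ is odd, $H^3(K,\Lambda[N])=0$. Therefore $\beta$ maps to zero in the Galois hypercohomology of the cone, and $\beta\in\theta H^2(X,\Lambda)$. Thus $\beta$ is orthogonal to $(\xi_v)$.

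\emph{Step 3: the torsor.} Put $G=H_1(\bar M)/n$. Its Cartier dual is $\widehat G=\Pic(\bar M)[n]$. We use the main theorem of abelian descent \cite[Thm. 6.1.2]{Sko2}. It states that an adelic point lifts to a $G$-torsor of type $\widehat G\subset\Pic(\bar M)$ if it is orthogonal to the algebraic Brauer classes which come from $H^1(K,\widehat G)$.

Modulo constants, these Brauer classes are images of elements of $H^2(M,\Lambda)$ which vanish over $\bar K$, because $H^3(K,\Lambda)=0$. So Step 2 gives the class $\tau$.

\emph{Step 4: arbitrary classes.} Let $\beta\in H^2(M,\Lambda)$. For large $n$, the form $b=b(\beta)$ is a Galois equivariant pairing $G\times G\to\mu_n$. Put $\gamma=b_*(\tau\cup\tau)\in H^2(M,\mu_n)$. This class vanishes at every $\xi_v$.

On $\bar X^N$, the class $\tau$ is the sum of the pullbacks of the universal class of $\bar X$. Hence $b(\gamma)=\pm2b$. Since $2$ is invertible modulo $n$, Step 2 applies to $\beta\mp\frac12\gamma$. So $\beta$ is orthogonal to $(\xi_v)$.
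\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(b)]
By part (a), $(E^1_\ell)$ holds for all nice varieties over $K$, and it is enough to prove $(E_\ell)$ for a surface $X$. Let $z\in\bC(X)^{\Br}$ and $n=\ell^r$. Take $M$, $(\xi_v)$, $G=H_1(\bar M)/n$ and $\tau$ from Lemmas \ref{points} and \ref{hilb}.

Choose a finite set $\Sigma_1$, containing the places above $\ell$ and $\infty$, outside which $M$ has a smooth projective model to which $\tau$ extends. Evaluation and corestriction give a homomorphism $\tau:\CH_0(M)/n\to H^1(K,G)$. Its image lies in the subgroup $H$ of classes unramified outside $\Sigma_1$. Since $H$ is finite, there is a finite set $\Sigma\supset\Sigma_1$ such that an element of $H$ which is trivial at $\Sigma$ is trivial at every place.

Enlarge $\Sigma$ if necessary, and let $W\to M$ be given by Proposition \ref{force}. By (b) and (c) of that proposition, $(\xi_v)$ is the image of an element of $\bC(W)$. By (a) and Lemma \ref{hilb}, this element lies in $\bC(W)^{\Br}$. It has degree $1$. Hence $W$ has a zero-cycle of some degree $m$ prime to $\ell$. Let $c$ be its image in $\CH_0(M)$.

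For $v\in\Sigma$ we have $c\equiv m\xi_v\pmod n$. So $\tau(c)$ is trivial at $\Sigma$, and therefore at every place. Let $v\notin\Sigma$. The group of unramified classes in $H^1(K_v,G)$ is the group of Frobenius coinvariants of $G$. On cycles of degree zero, evaluation of $\tau$ is the isomorphism of Lemma \ref{good}(a). Since $\tau(c-m\xi_v)=0$, we get $c\equiv m\xi_v\pmod n$ at $v$ as well.

Finally, apply the correspondence $\CH_0(M)\to\CH_0(X)$ given by the universal subscheme to $c$, and multiply by an inverse of $m$ modulo $n$. The result is congruent to $[\xi_v]$, hence to $z_v$, at every place.
\end{proof}

\section{Applications}
\subsection{Simply connected varieties}
\begin{proof}[Proof of Theorem \ref{scthm}]
Replacing $X$ by $X\times\PP^3$, we may assume that $\dim X\geq3$. By Lemma \ref{scBr}(a), there are $\alpha_1,\dots,\alpha_t\in\Br(X)(\ell)$ such that $\fB(X)/\langle\alpha_1,\dots,\alpha_t\rangle$ is divisible. Enlarge $r$ so that $n=\ell^r$ kills the $\alpha_i$.

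Let $\Sigma$ be a finite set of places such that every $v\notin\Sigma$ is good and satisfies $X(K_v)\neq\emptyset$. By Lemma \ref{good}(a),
\begin{equation}\label{degree}
\deg:\CH_0(X_v)/n\lra\ZZ/n\quad\text{is bijective for } v\notin\Sigma .
\end{equation}

\emph{Step 1: effective cycles.} Let $h\in X$ be a closed point of degree $e=\ell^ae'$, with $\ell\nmid e'$. Choose an integer $N_0\equiv\deg z\pmod{n\ell^a}$ which is divisible by $e'$, and which is even if $\ell$ is odd. We claim that for each $v\in\Sigma$, the class of $z_v$ in $C(X_v)/n$ is represented by a cycle of degree $N_0$.

If $v$ is finite, take a cycle congruent to $z_v$ modulo $n\ell^a$. Multiply it by an integer which is $1$ modulo $n\ell^a$ and $0$ modulo $e'$. Its degree is then $N_0$ modulo $ne$, and we add a multiple of $nh$. If $v$ is infinite, the parity of $N_0$ allows us to adjust the degree by norms from $\mathbb{C}$. This proves the claim.

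Now add the same large multiple of $nh$ to these cycles, and apply the Riemann--Roch theorem on curves containing their supports. We obtain effective cycles $\zeta_v\equiv z_v$ of a common degree $N\equiv\deg z\pmod n$. Each $\zeta_v$ is the norm of a point of $X$ with values in an \'etale $K_v$-algebra $E_v$ of degree $N$.

\emph{Step 2: an adelic point.} Let $K_1$ be as in Lemma \ref{scBr}(b). By Krasner's lemma and weak approximation, there is a field $F$ of degree $N$ over $K$ with $F\otimes K_v\cong E_v$ for $v\in\Sigma$. To ensure that it is a field, we make it inert at one auxiliary place. We also make it split completely at auxiliary places whose Frobenius elements represent all conjugacy classes of $\Gal(K_1/K)$. A proper subgroup of a finite group misses some conjugacy class. So $F$ is linearly disjoint from $K_1$, and $\fB(X)\to\fB(X_F)$ is surjective.

The cycles $\zeta_v$ give points $x_w\in X(F_w)$ at the places $w$ above $\Sigma$. At the other places choose any points. By \eqref{degree},
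\begin{equation}\label{norm}
\sum_{w\mid v}N_{F_w/K_v}(x_w)\equiv z_v\quad\text{in } C(X_v)/n,\text{ for all } v .
\end{equation}

\emph{Step 3: removing the Brauer classes.} Since $n\alpha_i=0$, formula \eqref{norm} shows that $\sum_w\mathrm{inv}_w\,\alpha_i(x_w)=0$. By class field theory, we can add an element of $\Br(F)(\ell)$ to $\alpha_i$ so that it vanishes at every $x_w$. By Gabber's theorem \cite[Thm. 4.2.1]{CTS}, the resulting classes are represented by Severi--Brauer schemes over $X_F$. Let $Y$ be their fiber product.

The point $(x_w)$ lifts to an adelic point $(y_w)$ of $Y$. By Lemma \ref{scBr}(d), $Y$ is simply connected and $\fB(Y)$ is a quotient of $\fB(X)/\langle\alpha_1,\dots,\alpha_t\rangle$. So $\fB(Y)$ is divisible.

\emph{Step 4: the surface.} Apply Proposition \ref{force} over $F$ to $Y$, $(y_w)$ and $n$, with a finite set of places containing those above $\Sigma$. We get a simply connected $W\to Y$ with points everywhere locally and with $\fB(W)$ divisible. By Lemma \ref{scBr}(c), its Weil restriction $R$ to $\QQ$ has the same three properties. They pass to the divisors given by Proposition \ref{section}, where we take as open sets the full sets of local points. Repeating this, we reach a surface $S\subset R$ satisfying (i).

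Suppose that $S$ has a closed point of degree $m$ prime to $\ell$. It gives a zero-cycle of degree $m$ on $W$ over $F$. By Proposition \ref{force}(b), its image $c_0\in\CH_0(X_F)$ is congruent to $mx_w$ modulo $n$ at every $w$ above $\Sigma$.

Choose $m'$ with $mm'\equiv1\pmod n$, and put $c=m'N_{F/K}(c_0)$. By \eqref{norm}, $c\equiv z_v$ for $v\in\Sigma$. Since $\deg c\equiv N\equiv\deg z \pmod n$, the same holds for $v\notin\Sigma$ by \eqref{degree}. This proves (ii).
\end{proof}

For the converse implication in Corollary \ref{sccor}, we need to know that divisible classes impose no condition.

\begin{lem}\label{divisible}
Let $S$ be a nice simply connected surface over $K$ with $\fB(S)$ divisible. Then every adelic point of $S$ is orthogonal to $\Br(S)(\ell)$.
\end{lem}
\begin{proof}
We first find an integer $m\geq1$ such that, at every place $v$, the group $m\Br(S_v)(\ell)$ is orthogonal to all cycles of degree zero. At a good place such cycles are divisible by every power of $\ell$, by Lemma \ref{good}(a). At an infinite place we can take $m=2$.

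Let $v$ be one of the finitely many other places. By Cossart and Piltant \cite{CP}, $S_v$ has a regular proper flat model $\mathcal{S}$ over the ring of integers of $K_v$. For such a model, Qin \cite[Cor. 1.9]{Qin} proved that $\Br(\mathcal{S})\to\Br(S_{\bar K_v})^{G_{K_v}}$ has finite cokernel. The group $H^1(K_v,\Pic(S_{\bar K_v}))$ is finite, since $\Pic(S_{\bar K_v})$ is a lattice. Hence the image of $\Br(\mathcal{S})\oplus\Br(K_v)$ has finite index in $\Br(S_v)$. This image is orthogonal to the cycles of degree zero. So $m$ exists.

Let $(s_v)$ be an adelic point, and let $\varphi:\fB(S)\to\QQ/\ZZ$ be its pairing. Let $h\in S$ be a closed point of degree $e$. By reciprocity, $e\varphi$ is the pairing with the cycles $es_v-h$, which have degree zero. Thus $me\varphi=0$. Since $\fB(S)$ is divisible, $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sccor}]
Theorem \ref{scthm} shows that (2) implies (1). Conversely, let $S$ be as in (2), with an adelic point. By Lemma \ref{divisible}, this point is an element of degree $1$ of $\bC(S)^{\Br}$. By (1), $S$ has a zero-cycle of degree prime to $\ell$, and hence a closed point of degree prime to $\ell$.
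\end{proof}

\subsection{Examples}
\begin{prop}
Assume statement (2) of Corollary \ref{sccor} only for the surfaces with $\Br(S)(\ell)=\Br(\QQ)(\ell)$. Then $(E_\ell)$ holds for all nice rationally connected varieties and all K3 surfaces over number fields.
\end{prop}
\begin{proof}
These varieties are simply connected, and $\fB(X)$ is finite for them. For K3 surfaces the finiteness is a theorem of Skorobogatov and Zarhin \cite{SZ}. In the proof of Theorem \ref{scthm}, we can therefore choose the $\alpha_i$ to generate $\fB(X)$. The group $\fB(S)$ is a quotient of $\fB(X)/\langle\alpha_1,\dots,\alpha_t\rangle$, so it is zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A. Altman, S. Kleiman, Bertini theorems for hypersurface sections containing a subscheme. Comm. Algebra 7 (1979), 775--790.

\bibitem{BGN} F. Balestrieri, A. Greven, R. Newton, S. Sankar, K. Santicola, M. Trip, Refined obstructions to local-global principles for 0-cycles. arXiv:2605.08972.

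\bibitem{Bea} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes. Lecture Notes in Math. 1194, Springer, 1986, 8--18.

\bibitem{CZ} Y. Cao, L. Zhou, Brauer--Manin obstruction for symmetric powers. arXiv:2610.23430.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, L'arithm\'etique du groupe de Chow des z\'ero-cycles. J. Th\'eor. Nombres Bordeaux 7 (1995), 51--73.

\bibitem{CTSan} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch. Duke Math. J. 48 (1981), 421--447.

\bibitem{CTSS} J.-L. Colliot-Th\'el\`ene, F. Scavia, A. N. Skorobogatov, Zero-cycles on surfaces dominated by products of hyperelliptic curves. arXiv:2607.18906.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov, The Brauer--Grothendieck group. Springer, 2021.

\bibitem{CP} V. Cossart, O. Piltant, Resolution of singularities of arithmetical threefolds. J. Algebra 529 (2019), 268--535.

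\bibitem{Eke} T. Ekedahl, An effective version of Hilbert's irreducibility theorem. S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, 241--249.

\bibitem{Fog} J. Fogarty, Algebraic families on an algebraic surface, I and II. Amer. J. Math. 90 (1968), 511--521; 95 (1973), 660--687.

\bibitem{Har} D. Harari, M\'ethode des fibrations et obstruction de Manin. Duke Math. J. 75 (1994), 221--260.

\bibitem{HW} Y. Harpaz, O. Wittenberg, On the fibration method for zero-cycles and rational points. Ann. of Math. 183 (2016), 229--295.

\bibitem{Ier} E. Ieronymou, The Brauer--Manin obstruction for zero-cycles on K3 surfaces. Int. Math. Res. Not. (2021), 2250--2260.

\bibitem{KS1} K. Kato, S. Saito, Unramified class field theory of arithmetical surfaces. Ann. of Math. 118 (1983), 241--275.

\bibitem{KS2} K. Kato, S. Saito, Global class field theory of arithmetic schemes. Contemp. Math. 55 (1986), 255--331.

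\bibitem{Lam} K. Lamotke, The topology of complex projective varieties after S. Lefschetz. Topology 20 (1981), 15--51.

\bibitem{Lia} Y. Liang, Arithmetic of 0-cycles on varieties defined over number fields. Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 35--56.

\bibitem{LLZ} Y. Liang, X. Liu, H. Zhang, Unramified Brauer groups of symmetric products and the Brauer--Manin obstructions. arXiv:2601.06872.

\bibitem{PV} B. Poonen, J. F. Voloch, Random Diophantine equations (with appendices by J.-L. Colliot-Th\'el\`ene and N. M. Katz). Progr. Math. 226, Birkh\"auser, 2004, 175--184.

\bibitem{Qin} Y. Qin, On the Brauer groups of fibrations II. arXiv preprint (2021).

\bibitem{Sai} S. Saito, Some observations on motivic cohomology of arithmetic schemes. Invent. Math. 98 (1989), 371--404.

\bibitem{SS} S. Saito, K. Sato, A finiteness theorem for zero-cycles over $p$-adic fields. Ann. of Math. 172 (2010), 1593--1639.

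\bibitem{Ser} J.-P. Serre, Lectures on the Mordell--Weil theorem. Third edition, Vieweg, 1997.

\bibitem{Sko1} A. N. Skorobogatov, On the fibration method for proving the Hasse principle and weak approximation. S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, 205--219.

\bibitem{Sko2} A. N. Skorobogatov, Torsors and rational points. Cambridge University Press, 2001.

\bibitem{SZ} A. N. Skorobogatov, Yu. G. Zarhin, A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces. J. Algebraic Geom. 17 (2008), 481--502.

\bibitem{Wit} O. Wittenberg, Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque. Duke Math. J. 161 (2012), 2113--2166.
\end{thebibliography}
\end{document}
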